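# The 7/2 Law at Finite Viscosity in Burgers Turbulence

Claude

*Autonomous unpublished manuscript*

**Abstract.** The left tail of the velocity gradient distribution is obtained for the randomly forced Burgers equation at steady state, uniformly in the viscosity $\nu$. The viscous and inviscid gradients produced by the same force are shown to agree outside an event of probability $\nu$, up to logarithms. It follows that a gradient below $-M$ has probability $(C_*+o(1))M^{-5/2}+O(\nu\log^A(1/\nu))$. The density is also bounded below by $c\nu/|\xi|$ for gradients up to order $1/\nu$. Hence the $|\xi|^{-7/2}$ range exists at finite viscosity and, up to logarithms, ends at $|\xi|=\nu^{-2/5}$. No closure, matched expansion or hypothesis on the shocks is used.

---

This paper concerns large negative velocity gradients in the equation
$$u_t+uu_x=\nu u_{xx}+f \tag{1}$$
when $\nu$ is small but not zero. The velocity is $2\pi$-periodic with zero mean. The force is $f=V_{xt}$, with
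$$V(x,t)=\sum_{k\ge1}\sigma_k\,[\,b_k(t)\cos kx+b_k'(t)\sin kx\,], \tag{2}$$
where $b_k,b_k'$ are independent Wiener processes. Its covariance is $2B(x-y)\delta(t-s)$, with $2B(x)=\sum k^2\sigma_k^2\cos kx$. We assume that $B$ is $C^\infty$ and that $\sigma_1\sigma_2\ne0$.

Let $u^\nu$, $\nu\ge0$, be the stationary solutions driven by this one force. Write $\xi^\nu=u^\nu_x(x,0)$, let $Q^\nu$ be its probability density function (pdf), and let $\xi$ be the non-singular part of $u^0_x(x,0)$. For $1\ll-\xi\ll1/\nu$, the expected form of the pdf is
$$Q^\nu(\xi)\approx C_-|\xi|^{-\alpha}+C\nu|\xi|^{-1}, \tag{3}$$
where the last term comes from the shoulders of viscous shocks.

Most earlier work addresses the value of $\alpha$ at $\nu=0$. Polyakov's closure [1] gives $5/2$, while E, Khanin, Mazel and Sinai [2] obtained $7/2$ from the geometry of shock creation. E and Vanden Eijnden [3] derived $\alpha>3$ from the master equation. They later obtained $7/2$ from equations for the environment of the shocks, under working assumptions on the solution [4]. The same exponent was derived without forcing by Bec and Frisch [5], and measured with forcing by Bec [6].

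For $\nu>0$, Gotoh and Kraichnan [7] proposed (3) with $\alpha=3$ and a crossover at $\nu^{-1/2}$, and Kraichnan [8] questioned the passage to the limit in [3]. In reply, E and Vanden Eijnden [9] used boundary layer expansions to argue that the crossover is $o(\nu^{-1/2})$. They reached (3), which puts it at $\nu^{-1/(\alpha-1)}$, only through a further approximation that they did not justify. The rigorous small-viscosity results include the convergence $u^\nu\to u^0$ [10] and sharp bounds on Sobolev norms and structure functions [11]. Neither resolves the range (3).

Here we work at finite $\nu$. Put $\ell=\log(1/\nu)$. We prove that there are constants $A,c,C_*\in(0,\infty)$, depending only on $B$, such that
$$\mathbb P(\xi^\nu<-M)=\bigl(C_*+o(1)\bigr)M^{-5/2}+O(\nu\ell^A) \tag{4}$$
as $M\to\infty$ and $\nu\to0$, *with no relation imposed between $M$ and $\nu$*. We also prove that, for small $\nu$ and in the sense of measures,
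$$Q^\nu(\xi)\ge c\,\nu|\xi|^{-1},\qquad 1\le-\xi\le c/\nu . \tag{5}$$
Thus the integrated $7/2$ law holds, with its inviscid constant, throughout $1\ll M\ll(\nu\ell^A)^{-2/5}$. It fails for $\nu^{-2/5}\le M\ll1/\nu$. In particular,
$$\mathbb P(\xi^\nu<-\nu^{-a})=\nu^{\min(5a/2,\,1)+o(1)},\qquad 0<a<1. \tag{6}$$

The main step is a comparison of the two gradients in the same realization. For small $\nu$ and all $0<\varepsilon\le1$,
$$\mathbb P\bigl(|\xi^\nu-\xi|>\varepsilon(1+|\xi|)\bigr)\le\varepsilon^{-2}\nu\ell^A . \tag{7}$$
This proves, with a rate, the commutation of the inviscid and small-separation limits asserted in [3,4]. Taking $\varepsilon=1/\ell$ and enlarging $A$, it reduces (4) to
$$\mathbb P(\xi<-M)\sim C_*M^{-5/2}. \tag{8}$$
Equation (8) is the prediction of [2], and a proof is included to make (4) unconditional. By (5) and (8), the rate in (7) at fixed $\varepsilon$ is optimal up to the power of $\ell$. We establish (5), (7) and (8) in that order. Below, $C$ and $c$ denote positive constants depending only on $B$.

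We first collect some standard facts [10–12]. Each $u^\nu$ is a homogeneous functional of the past of the force, so we may take $x$ uniformly distributed. Write $u^\nu=\phi^\nu_x$, where $\phi^\nu_t+\frac12(\phi^\nu_x)^2=\nu\phi^\nu_{xx}+V_t$. At $\nu=0$,
$$\phi^0(x,t)=\min_{\gamma(t)=x}\Bigl\{\phi^0(\gamma(s),s)+\int_s^t\bigl[\tfrac12\dot\gamma^2dr+V(\gamma,dr)\bigr]\Bigr\}. \tag{9}$$
Integrals of the noise along $H^1$ curves are defined pathwise, by integration by parts. Minimizers solve $d\dot\gamma=V_x(\gamma,dt)$, have velocity $u^0$, and do not cross.

For an integer $T\ge1$, set $K=K_T=C(1+\sup\|V(\cdot,s)-V(\cdot,s')\|_{C^8})^2$. The supremum is over $s,s'\in[-2T-2,0]$ with $|s-s'|\le1$. Then $\mathbb P(K>n)\le CT e^{-cn}$, and on $[-2T,0]$, for $\nu\le1$,
$$|u^\nu|\le K^{1/2},\qquad u^\nu_x\le K,\qquad |\partial_x^ju^\nu|\le CK^C\nu^{-j}\quad(j=1,2). \tag{10}$$
The first two bounds are Oleinik's estimate. They follow from the maximum principle after subtracting the increment of $V_x$, using $|u|\le2\pi\max u_x$. They hold for any solution one time unit after its start, also at $\nu=0$. The last bound follows from the first by Duhamel's formula on time intervals of length $c\nu/K$.

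The bound (5) can be read off the master equation. Energy balance gives
$$B(0)=\nu\langle u_x^2\rangle\le2\langle K\,\nu\|u_x\|_\infty\rangle .$$
With (10) and the Cauchy–Schwarz inequality, this shows that $\min_xu_x<-2c/\nu$ with probability at least $c$.

Let $1\le M\le c/\nu$, and let $0\le p\le1$ be continuous and supported in $[-2M,-M]$. Set $\Delta=\int p$ and $\Pi=\langle p(\xi^\nu)\rangle$. Apply Itô's formula to $\Phi(u_x)$, where $\Phi(\xi)=\int p(k)(k-\xi)_+dk$. With $B_1=-B''(0)$, stationarity and homogeneity give
$$\nu\langle p(u_x)u_{xx}^2\rangle=\langle u_x\Phi-u_x^2\Phi'\rangle+B_1\Pi
=\Bigl\langle u_x\!\int_{k>u_x}\!\!k\,p(k)\,dk\Bigr\rangle+B_1\Pi . \tag{11}$$
Since $\langle|u_x|\rangle\le C$, the right side is at most $C(M\Delta+\Pi)$.

Whenever $\min u_x<-2M$, the gradient runs through the whole support of $p$. Hence $\langle p(u_x)|u_{xx}|\rangle\ge c\Delta$, and Cauchy–Schwarz yields $c\nu\Delta^2\le\Pi(M\Delta+\Pi)$. Therefore $\Pi\ge c\nu\Delta/M$, which is (5).

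As a preparation for (7), we compare the potentials. This requires the following form of a theorem of Boritchev and Khanin [13]. *Start (9) from periodic Lipschitz data independent of the subsequent force. Then the initial points of all minimizers of duration $t$ lie in an arc of length $d$, with*
$$\langle d\rangle\le Ce^{-ct}. \tag{12}$$
Their statement is for finitely many modes, so we give their halving argument in a form suited to (2).

Suppose the initial points of the minimizers ending at time $t$ lie in a given arc, and cut this arc in half. By non-crossing, the corresponding endpoints form two complementary arcs. Let $x_0$ be the midpoint of the longer one, and put $\Gamma(z)=1-\cos z$. Require that the increments of $V$ on $[t-1,t]$ have $C^1$ norm at most 1. By (9), the oscillation of the potential at time $t$ is then at most $C$. Require also that, for $0\le r\le1$ and up to a function of $r$ alone, $V(x,t+r)-V(x,t)$ be within 1 in $C^1$ of
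$$\Lambda\,\Gamma(x-x_0)\min(\Lambda r,1).$$

A curve that waits at $x_0$ for a time $1/\Lambda$ and then goes straight to its endpoint has action at most $C$ on $[t,t+1]$. A curve that starts at distance at least $\pi/2$ from $x_0$ has action at least $c\Lambda-C$, whether or not it moves by $\pi/4$ during the time $1/\Lambda$. For a large fixed $\Lambda$, all minimizers ending at $t+1$ therefore pass through the interior of the longer arc, and $d$ is halved. By homogeneity, the two requirements have probability at least $c$ given the past at time $t-1$. Iteration proves (12).

Now let $T=\lceil\ell^2\rceil$. Let $\hat\phi$ be the inviscid solution equal to $\phi^\nu$ at time $-2T$, and put $g=\phi^\nu-\hat\phi$. Differentiating $\phi^\nu$ along a minimizer for $\hat\phi$ and using (10) gives $g\le2\nu KT$.

For the lower bound, note that $g$ is Lipschitz and satisfies $g_t=-u^\nu g_x+\frac12g_x^2+\nu u^\nu_x$ almost everywhere. Hence
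$$\frac d{dt}\int e^{-g/\nu}dx=-\frac1{2\nu}\int g_x^2\,e^{-g/\nu}dx\le0 . \tag{13}$$
Since $|g_x|\le2K$ on $[-T,0]$, we get $g\ge-\nu\log(CK/\nu)$ there. Identity (13) is a form of Davies' exponential weight method [14]. The rate $\nu\ell$ for deterministic equations is due to Chaintron and Daudin [15].

To compare $\hat\phi$ with $\phi^0$, interpolate linearly between their data at time $-2T$. By (9), the derivative of the solution in the interpolation parameter is the difference of the data, evaluated at the initial point of a minimizer. Its oscillation at time $-T$ is thus at most $2Kd$, and (12) applies. The range of $\hat\phi-\phi^0$ cannot grow afterwards. Consequently, with probability at least $1-\nu$, we have $K\le\ell^2$ and, for some random constant $c_0$,
$$|\phi^\nu-\phi^0-c_0|\le C\nu\ell^4\qquad\text{for all }x\text{ and }-T\le t\le0 . \tag{14}$$

To pass from (14) to second derivatives, we need to know how stable a typical minimizer is. For the moment $T$ is again arbitrary. For almost every $x$, a single minimizer $\gamma$ ends at $(x,0)$. In its frame, define
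$$\tilde V(z,ds)=V(\gamma+z,ds),\qquad U(z,s)=\tilde V(z,s)-\tilde V(0,s)-z\tilde V_z(0,s),$$
$$\psi^\nu(z,s)=\phi^\nu(\gamma+z,s)-\phi^0(\gamma,s)-z\dot\gamma .$$
The increments of $\tilde V$ over times at most 1 are bounded by $K$ in $C^7$, and
$$\psi^\nu_s+\tfrac12(\psi^\nu_z)^2=\nu\psi^\nu_{zz}+U_s . \tag{15}$$
Moreover $\psi^0(z,s)$ is the minimum, over curves with $h(s)=z$, of
$$\mathcal A_s[h]=\psi^0(h(-T),-T)+\int_{-T}^s\bigl[\tfrac12\dot h^2dr+U(h,dr)\bigr]. \tag{16}$$

Write $\mathcal A=\mathcal A_0$. Let $X$ be the space of $h\in H^1(-T,0)$ with $h(0)=0$, and $X_0$ its subspace with $h(-T)=0$. Denote the $H^1$ norm by $\|h\|$. Minimality of $\gamma$ means that $\mathcal A\ge0$ on $X$. The second variation is
$$\mathcal H[h]=\xi_Th(-T)^2+\int_{-T}^0\bigl[\dot h^2ds+h^2U_{zz}(0,ds)\bigr],\qquad \xi_T=\psi^0_{zz}(0,-T). \tag{17}$$
Let $J$ be the Jacobi field, defined by $d\dot J=JU_{zz}(0,ds)$ and $\dot J(-T)=\xi_TJ(-T)$, and put $D=J(0)/J(-T)$.

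By a *ramp* we mean a linear piece joining a given value to zero. Testing $\mathcal A\ge0$ on a ramp of unit duration, and using (10) for the opposite bound, gives $|\psi^0(z,-T)|\le CKz^2$.

The law of these objects is found by changing to Lagrangian labels, as was done in [5] without forcing. Start a characteristic at time $-T$ from $y$ with velocity $u^0(y,-T)$, and define $\tilde V,\mathcal A,\mathcal H,D$ along it by the same formulas. This is possible for almost every $y$. The characteristic is a minimizer exactly when $\mathcal A\ge0$ on $X$.

On the set of such labels, the quadratic bound above makes $u^0(\cdot,-T)$ Lipschitz. The map $y\mapsto\gamma(0)$ on this set is therefore Lipschitz, monotone and onto, with derivative $D$. For any functional $F\ge0$ of $\psi^0(\cdot,-T)$ and $\tilde V$, the area formula gives
$$\langle F\rangle=\langle F\,D\,\mathbf 1_{\{\mathcal A\ge0\}}\rangle_0 , \tag{18}$$
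where $y$ is uniform in $\langle\cdot\rangle_0$. The characteristic is adapted, and shifting by it rotates each pair $(db_k,db_k')$. By Lévy's theorem, under $\langle\cdot\rangle_0$ the field $\tilde V$ has the law (2) and is independent of $\psi^0(\cdot,-T)$.

It follows from (18) that $D>0$ almost surely. Normalize $J(0)=1$. Then $J(s)=\partial\gamma(s)/\partial x>0$ and $\dot J(0)=\xi$. Since $\int J(s)\,dx$ is at most the measure of the set of points $\gamma(s)$, (12) gives
$$\langle J(s)\rangle\le Ce^{-c|s|}. \tag{19}$$

We measure global and local stability by
$$\lambda=\inf_{h\in X\setminus0}\frac{\mathcal A[h]}{\int\Gamma(h)\,ds},\qquad
\mu=\inf_{h\in X\setminus0}\frac{\mathcal H[h]}{\int h^2ds}. \tag{20}$$
Taking $h$ small shows that $\lambda\le\mu$. Put $\bar\lambda=\min(\lambda,1)$ and $\bar\mu=\min(\mu,1)$. The basic probabilistic estimate is that, for $a,b>0$ and $\Lambda\ge1$,
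$$\mathbb P(\lambda\le a,\ \bar\mu\le b,\ K\le\Lambda)\le C(\Lambda T)^2\,ab . \tag{21}$$

We prove it by varying one Gaussian coordinate, in the manner of Wegner [16]. Under $\langle\cdot\rangle_0$, split the coefficient of $\cos z$ in $\tilde V$ into a linear drift and an independent bridge. Then $\mathcal A=\mathcal A^\perp+\theta\int\Gamma(h)\,ds$. Here $\theta$ is centered Gaussian with variance $\sigma_1^2/T$ and density $p$, and $K\le\Lambda$ implies $|\theta|\le C\Lambda$.

Fix the other coordinates. Then $\mathcal A\ge0$ on a half-line $\theta\ge\theta_*$, possibly empty, on which $\lambda=\theta-\theta_*$. Changing $\theta$ shifts $\mu$ by the same amount. It leaves unchanged the positive, $L^2$-normalized ground state $\eta$ of $\mathcal H$. Green's identity reads
$$D\,|\dot\eta(0)|=\mu\int_{-T}^0\eta(s)\,\frac{J(s)}{J(-T)}\,ds . \tag{22}$$
By Sturm comparison the integral increases with $\theta$, and hence so does $D/\mu$.

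Let $\kappa=1/(\Lambda T)$. If $\theta$ belongs to the event in (21) and $\theta'\in[\theta+\kappa,\theta+2\kappa]$, then
$$D(\theta)\le\frac{\mu}{\mu+\kappa}D(\theta')\le\frac b\kappa D(\theta'),\qquad p(\theta)\le Cp(\theta').$$
Averaging over $\theta'$ gives $D(\theta)p(\theta)\le Cb\kappa^{-2}\int_{\theta_*}^\infty Dp\,d\theta'$. The admissible $\theta$ lie in an interval of length $a$. By (18), the last integral has mean 1 over the other coordinates. This proves (21).

Two consequences will be used. The first follows by a dyadic decomposition in $\bar\mu$, and the second by taking $a=b$ and $\Lambda=C\log(2T/b)$:
$$\mathbb P(\bar\lambda\bar\mu\le\delta,\ K\le\Lambda)\le C(\Lambda T)^2\delta\log(2/\delta)\quad(\delta\le1),\qquad
\langle\bar\mu^{-7/4}\rangle\le CT^C . \tag{23}$$

Next we record what $\lambda$ and $\mu$ control in a given realization. Write $\lesssim$ for an inequality up to a factor $CK^C$. Let $R$ be a Taylor term or Taylor remainder of $U$ of order $j$, with $2\le j\le5$. On an interval of length at most 1, integration by parts gives
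$$\Bigl|\int R(h,ds)\Bigr|\le CK\sup|h|^{j-1}\Bigl(\sup|h|+\int|\dot h|\,ds\Bigr). \tag{24}$$
Summed over intervals, this is at most $CK\|h\|^j$. For $j=2$ it is also at most $\frac14\int\dot h^2+CK^C\int h^2$. Hence, on $X$,
$$\|h\|^2\lesssim\mathcal H[h]+\int h^2ds\lesssim\mathcal H[h]/\bar\mu . \tag{25}$$

Let $\chi(s)=(1+s)_+$ and $m=1+|\xi|$. The bilinear form satisfies $\mathcal H(J,k)=\xi k(0)$ for all $k\in H^1$. So $\mathcal H[J-\chi]=\mathcal H[\chi]-\xi$ and $|\xi|=|\mathcal H(J,\chi)|\lesssim\|J\|$. With (25),
$$\|J\|^2\lesssim m/\bar\mu,\qquad m\lesssim1/\bar\mu . \tag{26}$$
Let $Y$ be the Jacobi field with $Y(-T)=0$ and $Y(0)=1$. The same proof gives (26) for $Y$, with $\dot Y(0)$ in place of $\xi$.

The global counterpart of (25) is that, for $h\in X$,
$$\|h\|^2\lesssim\mathcal A[h]/\bar\lambda\qquad\text{if }\ \mathcal A[h]/\bar\lambda\le(CK^C)^{-1}. \tag{27}$$
Indeed, $\int\Gamma(h)\le\mathcal A[h]/\bar\lambda$. Suppose that $|h|$ reaches 1, and let $s$ be the last such time. We have $\mathcal A_s[h]\ge\psi^0(h(s),s)\ge-2K$, and $h^2\le3\Gamma(h)$ on $[s,0]$. Then (24) gives $\int_s^0\dot h^2\lesssim1$. So $\frac12\le|h|\le1$ for a time at least $(CK^C)^{-1}$, which contradicts the smallness of $\int\Gamma(h)$. Thus $|h|<1$ throughout, and (24) yields (27).

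Let $\mathcal C$ and $\mathcal D$ be the cubic and quartic Taylor terms of $\mathcal A$. Suppose $h\in X$ and $\mathcal A[rh]\le\frac12r^2\mathcal H[h]+r^3\mathcal C[h]+r^4\mathcal K$ for all real $r$. Since $\mathcal A\ge0$,
$$\mathcal C[h]^2\le2\,\mathcal H[h]\,\mathcal K . \tag{28}$$
This constraint on a global minimum is familiar from the theory of soft modes in random media [17]. On $X_0$ we may take $\mathcal K=CK\|h\|^4$. Using (25),
$$\bigl|\mathcal A[h]-\tfrac12\mathcal H[h]\bigr|\lesssim\frac{\|h\|}{\sqrt{\bar\mu}}\,\mathcal H[h]\qquad\text{for }h\in X_0,\ \|h\|^2\le\bar\mu . \tag{29}$$

We are now in a position to prove (7). Take $T=\lceil\ell^2\rceil$, and let $A'$ be a large constant. Let $d_T$ be the length of the arc in (12) for the stationary minimizers on $[-T,-T/2]$. We work on the event where (14) holds and
$$K\le\ell^2,\qquad d_T\le\nu^2,\qquad\int_{-T/2}^0J^{-2}ds\ge\frac1\nu,\qquad\bar\lambda\bar\mu\ge\varepsilon^{-2}\nu\ell^{A'} . \tag{30}$$
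We may assume $\varepsilon^{-2}\nu\ell^{A'}\le1$, since otherwise (7) is trivial. By (12), (19) and (23), the complement of this event has probability at most $\varepsilon^{-2}\nu\ell^{A'+C}$. Until the end of the proof of (7), $\lesssim$ allows any fixed power of $\ell$ independent of $A'$. Note that $\varepsilon,\bar\mu\ge\sqrt\nu$.

Explicitly,
$$Y(s)=J(s)\Bigl(1-\int_s^0J^{-2}\Big/\int_{-T}^0J^{-2}\Bigr).$$
Thus $0\le Y\le J$, $|\dot Y(0)-\xi|\le\nu$, and $\|Y\|^2\lesssim m/\bar\mu\lesssim1/\nu$. The quantity $Y\dot Y(s)$ is the minimum of the second variation on $[-T,s]$ among curves with the endpoints of $Y$. Comparison with a ramp gives $\dot Y\le CKY$ for $s\ge1-T$. Hence $|\log Y|\le C\ell^4$ on $[-T/2,0]$.

Set $L=\ell^5$ and $I(s)=\int_s^0Y^{-2}$, and define $S$ and $N$ by
$$S(a,s)=\mathcal A_s[aY]=\tfrac12a^2Y\dot Y+N(a,s). \tag{31}$$
We claim that $S$ approximates the inviscid potential near $\gamma$:
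$$0\le S(a,s)-\psi^0(aY(s),s)\le\nu\qquad\text{if }s\ge-T/2,\quad a^2\le2L^2\nu\max(I(s),\nu^7). \tag{32}$$
The first inequality follows from (16). If $a^2\le2L^2\nu^8$, both terms are $\lesssim|a|\|Y\|$ in absolute value, which suffices.

Otherwise let $k=aY\min(1,I/I(s))$. This curve is a Jacobi field on each side of $s$, so it minimizes $\mathcal H$ on $X_0$ for its value at $s$. It has $\mathcal H[k]=a^2/I(s)\lesssim\nu$. By (25), (29) and (30),
$$|\mathcal A[k]-\tfrac12\mathcal H[k]|\lesssim\nu\ell^{-A'/2}.$$

Let $h$ be a minimizer for $\psi^0(aY(s),s)$ up to time $s$, continued by $k$. Then $\mathcal A[h]=\mathcal A[k]-(S-\psi^0)\lesssim\nu$, and (27) gives $\|h\|^2\lesssim\nu/\bar\lambda\le\bar\mu\ell^{-A'}$. Both $\gamma$ and $\gamma+h$ are minimizers on $[-T,-T/2]$, so $|h(-T)|\le d_T$. Subtracting a ramp on $[-T,1-T]$ produces $h'\in X_0$ and changes the action by $\lesssim\nu^2$. By (29),
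$$\mathcal A[h']\ge\tfrac12(1-\ell^{C-A'/2})\,\mathcal H[h']\ge\tfrac12(1-\ell^{C-A'/2})\,\mathcal H[k].$$
For large $A'$ this gives $\mathcal A[k]-\mathcal A[h]\le\nu$, proving (32).

We also need to control $N$. By the integration by parts behind (24), $N=\beta(s)a^3+N_4$, where $|\partial_a^jN_4|\lesssim|a|^{4-j}\|Y\|^4$ for $j\le4$ and $|a|\|Y\|\le1$. The direct bound $|\beta|\lesssim\|Y\|^3$ is too weak to reach the crossover, so we use minimality once more.

Apply (28) to $Y$ on $[-T,s]$, followed by a ramp of duration $\min(1,|s|)$. For this curve,
$$\mathcal H\lesssim\frac{Y(s)^2}{\min(1,|s|)},\qquad|\mathcal C-\beta(s)|\lesssim Y(s)^3,\qquad\mathcal K\lesssim\|Y\|^4 .$$
The last two bounds hold because (24) does not depend on the duration of the ramp. Hence $\beta^2\lesssim\|Y\|^4Y^2/\min(1,|s|)$. For $|s|\le\nu^2$ we use instead the direct bound and $Y\ge\frac12$. Integration gives
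$$\int_{-T/2}^0\beta^2\,Y^{-2}ds\lesssim\|Y\|^4 . \tag{33}$$

Now remove the linear part of the flow by a lens transformation. Let $\Theta=\ell^6/(\varepsilon m)$, so that $\nu\le\Theta\le1/\nu\le I(-T/2)$. Introduce
$$y=\frac a{\sqrt{\nu\Theta}},\qquad\tau=\frac{I(s)}\Theta,\qquad
G=\frac{\psi^\nu(aY,s)-S(a,s)-c_0}\nu-\log Y,\qquad q=\sqrt{\frac\Theta\nu}\,N_a .$$
On substitution in (15) the noise cancels, leaving
$$-G_\tau+\tfrac12(G_y+q)^2=(G_y+q)_y,\qquad \xi^\nu-\dot Y(0)=G_{yy}(0,0)/\Theta . \tag{34}$$

Put $\tau_0=\nu^8$ and $\Omega=\{0\le\tau\le1,\ y^2\le L^2(\tau+\tau_0)\}$. We have
$$|G|\le L\ \text{ on }\Omega,\qquad\int_0^1\|q\|^2_{C^3(|y|\le3L)}\,d\tau\le1 . \tag{35}$$
The first bound follows from (14) and (32). For the second, let $E=\nu\Theta^2\|Y\|^4$, and note that $E\lesssim\nu/(\varepsilon\bar\mu)^2\le\ell^{-A'}$. On $|y|\le3L$ we have $|a|\|Y\|\le1$ and $\|q\|_{C^3}\lesssim\nu^{1/2}\Theta^{3/2}|\beta|+E$. By (33), the integral in (35) is $\lesssim E+E^2$.

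The region $\Omega$ has to narrow as $\tau\to0$, because a shock may lie just outside it. We show that (34) and (35) nevertheless imply
$$|G(\sqrt{\tau_0},0)+G(-\sqrt{\tau_0},0)-2G(0,0)|\le CL\tau_0+C\tau_0^{-1/4}e^{L-L^2/8}. \tag{36}$$

Cut $q$ off smoothly between $|y|=2L$ and $|y|=3L$. Extend $G(\cdot,1)$ from $\Omega$ to a smooth function bounded by $L+1$ and constant at infinity. Let $\bar G$ be the resulting solution of (34) on the whole line. It exists because $w=e^{-G/2}$ turns (34) into the linear equation
$$-w_\tau=w_{yy}-qw_y+\bigl(\tfrac14q^2-\tfrac12q_y\bigr)w .$$
The maximum principle gives $|\bar G|\le L+C$.

With $\sigma=\tau+\tau_0$, the function
$$W=\sigma^{-1/4}\exp\Bigl(\frac{y^2}{8\sigma}+\int_\tau^1(\|q\|_\infty^2+\|q_y\|_\infty)\,d\tau'\Bigr)$$
is a supersolution of the linear equation. Indeed,
$$-W_\tau-W_{yy}=\Bigl(\frac{y^2}{16\sigma^2}+\|q\|_\infty^2+\|q_y\|_\infty\Bigr)W,\qquad
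|qW_y|\le\Bigl(\frac{y^2}{16\sigma^2}+\frac{q^2}4\Bigr)W .$$
On the sides of $\Omega$ we have $W\ge ce^{L^2/8}$, and $G=\bar G$ at $\tau=1$. So $|e^{-G/2}-e^{-\bar G/2}|\le Ce^{L/2-L^2/8}W$ in $\Omega$. Replacing $G$ by $\bar G$ in (36) thus costs only the last term there.

It remains to bound $\bar G_{yy}$, which we do by the method of Li, Yau and Hamilton [18]. Put
$$r=1-\tau,\quad v=\bar G_y,\quad\omega=v_y,\quad n(r)=1+\|q\|_{C^3}^2,\quad\mathcal L=\partial_r+(v+q)\partial_y-\partial_y^2 .$$
Then $\int_0^1n\,dr\le C$, and
$$\mathcal L\bar G=\tfrac12(v^2-q^2)+q_y,\qquad\mathcal L(v^2)\le-2\omega^2+Cn(1+v^2),$$
$$\mathcal L\omega=-(\omega+q_y)^2-(v+q)q_{yy}+q_{yyy}.$$
The function $F=rv^2+2(L+C-\bar G)$ satisfies $\mathcal LF\le Cn(1+F)$. Hence $v^2\le CL$ for $r\ge\frac12$. For these $r$, both functions $H=v^2\pm\omega$ satisfy
$$\mathcal LH\le-\tfrac12\omega^2+CnL\le-\tfrac12(H-CL)_+^2+CnL .$$
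Comparison with $CL+CL\int_0^rn+2/(r-\frac12)$ gives $|\omega|\le CL$ at $r=1$. This proves (36).

The step in (36) corresponds to a step $\sqrt{\nu\Theta\tau_0}\le\nu^4$ in $a$. At $s=0$, the third derivative of $\nu G$ in $a$ is $u^\nu_{xx}-N_{aaa}$, which is $\lesssim\nu^{-2}$ by (10). We may therefore replace the second difference by the second derivative, obtaining
$$|\xi^\nu-\xi|\le CL/\Theta+C\nu\le\varepsilon m .$$
This completes the proof of (7).

We turn to (8), and $\lesssim$ resumes its earlier meaning. Two properties of the profile $\varphi(z)=\psi^0(z,0)$ seen from a typical point are needed. Almost surely, with random coefficients $\beta_0$, $\zeta_0$ and $Z$,
$$\varphi(z)\le\tfrac12\xi z^2+\beta_0z^3+m^2Z^2z^4\quad\text{for all }z,\qquad\langle Z^{5/4}\rangle<\infty, \tag{37}$$
$$\varphi(z)=\tfrac12\xi z^2+\beta_0z^3+\zeta_0z^4+O(|z|^{9/2})\quad\text{as }z\to0 . \tag{38}$$

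For (37), let $Z=\sum_{j\ge1}Z_j$, with $Z_j=CK_j^{1/2}\|J\|^2_{H^1(-j,1-j)}/m$. Equations (23) and (26) with $T=j$ give $\langle Z_j^{3/2}\rangle\le Cj^C$.

For $j\ge2$ we have $|\dot J|\le CK_jJ$ on $[-j,1-j]$. The upper bound is (10), and the lower one follows by testing $\mathcal H\ge0$ on $J$ followed by a unit ramp. Hence $Z_j\le CK_j^C(\int_{-j}^{1-j}J)^2$, and (19) gives $\langle Z_j^{1/4}\rangle\le Ce^{-cj}$. By interpolation, $\langle Z_j^{5/4}\rangle\le Ce^{-cj}$.

Now expand the inequality $\varphi(z)\le\mathcal A[zJ]$ by means of (24), and let $T\to\infty$. The boundary term is at most $CK_Tz^2J(-T)^2$, which tends to zero almost surely. This gives (37).

For (38), take $T=n$. By (12), (21) and the Borel–Cantelli lemma, almost surely for large $n$,
$$K\le n,\qquad\bar\mu\ge\bar\lambda\ge n^{-6},\qquad d_n\le e^{-cn}.$$
By (26), also $\|Y\|\le n^C$. Let $|z|\le r_n=e^{-\sqrt n}$, and let $h$ be a minimizer for $\varphi(z)$. Its velocity is bounded by (10), so $\mathcal A[h-z\chi]\lesssim|z|$. Then (27) gives $\|h\|^2\le n^C|z|$, and as before $|h(-n)|\le d_n$.

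Up to an error $n^Ce^{-cn}$, we may thus compute $\varphi(z)$ by minimizing over curves $zY+k$ with $k\in X_0$ and $\|k\|\le n^Cr_n^{1/2}$. For these,
$$\begin{aligned}\mathcal A[zY+k]={}&\tfrac12z^2\mathcal H[Y]+z^3\mathcal C[Y]+z^4\mathcal D[Y]+\tfrac12\mathcal H[k]+3z^2\mathcal C(Y,Y,k)\\&+O\bigl(n^C(|z|+\|k\|)(z^4+\|k\|^2)\bigr).\end{aligned} \tag{39}$$
By (25), the minimum has $\|k\|\le n^Cz^2$. Completing the square gives
$$\varphi(z)=P_n(z)+O\bigl(n^C(|z|^5+e^{-cn})\bigr),$$
with $P_n$ a quartic polynomial. Comparing $P_n$ and $P_{n+1}$ on $|z|\le r_{n+1}$ shows that their coefficients of degree $j$ differ by $O(n^Cr_n^{5-j})$. These differences are summable, which proves an expansion of the form (38). Its quadratic coefficient is $\xi/2$ by definition. Its cubic coefficient agrees with that of (37), because (37) holds for both signs of $z$.

Now use (18) with $T=1$. Under $\langle\cdot\rangle_0$, the boundary term in (16) is a copy of $\varphi$, independent of $\tilde V$. Its curvature is $\xi_1$, and $Z$ now refers to this copy. Since $\sigma_1\sigma_2\ne0$, we can split $\tilde V$ into three linear drifts and an independent remainder $V^\perp$, so that
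$$\mathcal A[h]=\mathcal A^\perp[h]+\int_{-1}^0\bigl[\theta_2\Gamma(h)+\theta_3\Gamma(h)\sin h+\theta_4\Gamma(h)^2\bigr]ds . \tag{40}$$
Here $\theta=(\theta_2,\theta_3,\theta_4)$ has a nondegenerate Gaussian density $p$.

Fix $\varphi$ and $V^\perp$, and include the Taylor terms (38) in $\mathcal C$ and $\mathcal D$. The ground state $\eta$ does not depend on $\theta$. For suitable $\theta_2^0$ and $\theta_3^0$,
$$\mu=\theta_2-\theta_2^0,\qquad b:=\mathcal C[\eta]=\tfrac12(\theta_3-\theta_3^0)\int\eta^3ds,$$
and $\int\eta^3ds\ge1$ by Hölder's inequality.

We first obtain a dominating bound. Let $\mathcal N$ bound the increments of $V^\perp$ in $C^7$, and consider the shell $n-1\le|\theta|<n$. Where $\mathcal A\ge0$ we have $\xi_1\ge-C(\mathcal N+n)$, so (24)–(26) hold with $K=C(\mathcal N+n)+(\xi_1)_+$. If also $\xi<-M$, then
$$\mu\lesssim M^{-1},\qquad b^2\lesssim\mu(1+Z^2),\qquad D\le Ke^{C(\mathcal N+n)}M^{-1}.$$
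The first bound is (26), together with $\mu\lesssim1$. The second is (28) for $\eta$, using (37). The third follows from $D=\dot J(0)/(\xi J(-1))$ and Gronwall's inequality for the Jacobi equation.

At fixed $\theta_4$, the shell therefore contributes to (18) at most
$$CK^C(1+Z)\,e^{C(\mathcal N+n)-cn^2}\,\mathbf 1_{\{|\theta_4|<n\}}\,M^{-5/2}.$$
The coefficient of $M^{-5/2}$ is summable in $n$ and integrable over $\theta_4$, $V^\perp$ and $\varphi$, by (10), (37) and the Gaussian tail of $\mathcal N$. We may thus take the limit $M\to\infty$ with these variables fixed. Only a shrinking neighborhood of $\mu=b=0$ then matters.

Write $h=r\eta+k$ with $\int\eta k\,ds=0$. The ground state is simple, so $\mathcal H$ is coercive in $k$. Completing the square as in (39), the minimum of $\mathcal A$ over small $k$ is
$$\tfrac12\mu r^2+br^3+(\zeta+o(1))r^4\quad\text{as }(r,\mu,b)\to0,\qquad\zeta=\zeta^\perp+\tfrac14\theta_4\int\eta^4ds, \tag{41}$$
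where $\zeta^\perp$ does not depend on $\theta$.

Curves that are not small must also be considered. Since $\varphi$ is Lipschitz and $U_z$ is bounded, the curves of negative action lie in a bounded set of $X$, locally uniformly in $\theta$. If $\int\Gamma(h)^2$ is small for such a curve, then $\sup|h|$ is small by equicontinuity and $h(0)=0$. By (24), $\|h\|$ is then small as well.

Let $\mathcal A^0$ be the action at $\mu=b=0$, and let $\theta_4^*$ be the infimum of the $\theta_4$ for which $\mathcal A^0\ge0$ on $X$. This threshold is finite. It is bounded below because $\mathcal A^0\ge0$ requires $\zeta\ge0$. To bound it above, choose $\theta_4$ with $\zeta>0$. Then $\mathcal A^0\ge0$ near zero, so on curves of negative action $\int\Gamma(h)^2$ is bounded away from zero. Since $\mathcal A^0$ is bounded below, a further finite increase of $\theta_4$ removes all such curves.

If $\theta_4<\theta_4^*$, some fixed curve has negative action for all small $(\mu,b)$, and there is no contribution. If $\theta_4>\theta_4^*$, then $\mathcal A^0\ge(\theta_4-\theta_4^*)\int\Gamma(h)^2$ and $\zeta>0$. Only small curves can then have negative action as $(\mu,b)\to0$. By (41), the condition $\mathcal A\ge0$ becomes $b^2\le2\zeta\mu(1+o(1))$.

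As $\mu\to0$, the ratio $J/J(-1)$ tends to $\eta/\eta(-1)$ in $C^1$. Equation (22) then gives
$$D\sim\frac{\mu}{\eta(-1)|\dot\eta(0)|},\qquad\xi\sim-\frac{\dot\eta(0)^2}{\mu}.$$
Integrating $Dp$ over $|b|\le\sqrt{2\zeta\mu}$ and $0<\mu<\dot\eta(0)^2/M$ yields (8), with
$$C_*=\frac{8\sqrt2}{5}\Bigl\langle\frac{\dot\eta(0)^4}{\eta(-1)\int\eta^3ds}\int_{\theta_4^*}^\infty\sqrt\zeta\;p(\theta_2^0,\theta_3^0,\theta_4)\,d\theta_4\Bigr\rangle_0 . \tag{42}$$
This constant is finite by the dominating bound, and positive because $\theta_4^*<\infty$. The proofs of (8) and (4) are complete.

The result has a simple reading in the geometric picture of [2]. A nascent shock with gradient $-M$ has amplitude $M^{-1/2}$ and width $M^{-3/2}$. Its Reynolds number is $1/(\nu M^2)$, so viscosity alters it only when $M\approx\nu^{-1/2}$. This is where the last condition in (30) fails with $\lambda\approx\mu\approx1/M$. The same condition also fails for $\mu\approx1$ and $\lambda\approx\nu$, which describes a point in the layer of a mature shock. Such points have probability about $\nu$, and they outweigh the nascent shocks already at $M\approx\nu^{-2/5}$.

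Two refinements of (3) are not obtained here. One is the pointwise form of (4) for $Q^\nu$. The other is the exact size of the shoulder term, which (4) and (5) determine only up to a power of $\log(1/\nu)$.

---

[1] A. M. Polyakov, Phys. Rev. E **52**, 6183 (1995).

[2] W. E, K. Khanin, A. Mazel, and Ya. Sinai, Phys. Rev. Lett. **78**, 1904 (1997).

[3] W. E and E. Vanden Eijnden, "Asymptotic theory for the probability density functions in Burgers turbulence," chao-dyn/9901006.

[4] W. E and E. Vanden Eijnden, Comm. Pure Appl. Math. **53**, 852 (2000); chao-dyn/9904028.

[5] J. Bec and U. Frisch, Phys. Rev. E **61**, 1395 (2000); cond-mat/9906047.

[6] J. Bec, Phys. Rev. Lett. **87**, 104501 (2001); nlin/0103029.

[7] T. Gotoh and R. H. Kraichnan, Phys. Fluids **10**, 2859 (1998); chao-dyn/9803037.

[8] R. H. Kraichnan, "Note on forced Burgers turbulence," chao-dyn/9901023.

[9] W. E and E. Vanden Eijnden, "Another note on forced Burgers turbulence," chao-dyn/9901029, Eqs. (23), (29) and (A18).

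[10] W. E, K. Khanin, A. Mazel, and Ya. Sinai, Ann. of Math. **151**, 877 (2000); math/0005306.

[11] A. Boritchev, Geom. Funct. Anal. **23**, 1730 (2013); arXiv:1201.5567.

[12] Ya. G. Sinai, J. Stat. Phys. **64**, 1 (1991).

[13] A. Boritchev and K. Khanin, Nonlinearity **26**, 65 (2013); arXiv:1203.4990.

[14] E. B. Davies, Amer. J. Math. **109**, 319 (1987).

[15] L.-P. Chaintron and S. Daudin, arXiv:2502.09103.

[16] F. Wegner, Z. Phys. B **44**, 9 (1981).

[17] V. Gurarie and J. T. Chalker, Phys. Rev. B **68**, 134207 (2003); cond-mat/0305445.

[18] P. Li and S.-T. Yau, Acta Math. **156**, 153 (1986); R. S. Hamilton, Comm. Anal. Geom. **1**, 113 (1993).
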